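# Principalization on foliated manifolds of arbitrary rank by blow-ups with smooth centres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belotto proved that an ideal on a manifold with a log canonical or monomial foliation of rank one can be principalized by blow-ups with smooth centres that preserve the class of the foliation. In arbitrary rank this was known only with local blow-ups, or with weighted blow-ups of orbifolds. We prove it in every rank with ordinary global blow-ups, functorially, and simultaneously for any finite chain of nested foliations. As consequences we obtain uniform resolution in families over any base, and resolution of foliations with Darboux first integrals by blow-ups with smooth centres.

## 1. Introduction

### 1.1. Setting

Manifolds are pure-dimensional and analytic over $\mathbb K=\mathbb R$ or $\mathbb C$. A *log manifold* $(M,E)$ is a manifold with a finite ordered collection $E$ of smooth hypersurfaces having simple normal crossings. Empty members of $E$ are ignored. Put $\mathcal D=\mathrm{Der}_M(-\log E)$. A *foliation* is a coherent subsheaf $\theta\subset\mathcal D$ closed under the Lie bracket. It need not be saturated.

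A *centre* is a closed submanifold $C$ such that, in suitable local coordinates, $C$ is a coordinate subspace and the members of $E$ are coordinate hyperplanes. A *blow-up* always means the ordinary blow-up $\sigma:M'\to M$ of a centre. We write $F$ for its exceptional divisor and $u$ for a local equation of $F$. The boundary $E'$ consists of the strict transforms of the members of $E$, followed by $F$. For a module $\Phi$ of vector fields, $\sigma^*\Phi$ is the $\mathcal O_{M'}$-module generated by their meromorphic lifts.

Let $\theta_C$ be the kernel of the map $\theta\to N_C$ to the normal bundle. The centre is **$\theta$-admissible** if the image of this map is a subbundle. This is Belotto's notion [B2, §4], except that we allow the rank to differ between components of $C$. In rank one it says that each component is invariant or transverse.

The transforms of $\theta$, and of an ideal $I$ with $C\subset V(I)$, are
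$$\theta'=\sigma^*\theta_C,\qquad I'=u^{-1}I\,\mathcal O_{M'} .$$
Then $\theta'$ is a foliation on $(M',E')$.

We consider three classes of foliations.

* *Log smooth:* $\theta$ is a subbundle of $\mathcal D$.
* *$R$-monomial*, for a subring $R\subset\mathbb K$: $\theta$ is saturated in $\mathcal D$, and at each point there are centred coordinates $(w,z)$ in which $E$ is given by some of the $z_j$ and $\theta$ has a basis consisting of the $\partial_{w_i}$ and of diagonal fields $\delta_i=\sum_j\alpha_{ij}z_j\partial_{z_j}$ with $\alpha_{ij}\in R$.
* *Log canonical and locally free.* The definition is recalled in §5.

### 1.2. Previous results

The problem is to principalize an ideal while preserving the class of the foliation [B2, Problem 1.1].

* Belotto solved it in rank one [B1, Theorem 1.1], and for $\theta$-invariant ideals [B0].
* In [B2] he treated arbitrary rank using *local* blow-ups, whose centres need not lie in $V(I)$. He notes that this algorithm can be globalized when $\dim M\le3$.
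* Abramovich, Belotto da Silva, Temkin and Włodarczyk [ABTW], building on [ATW], gave a global functorial solution in arbitrary rank using *weighted* blow-ups. The output is an orbifold. They deduced an orbifold resolution of Darboux integrable foliations.
* Belotto da Silva and Spicer [BS] showed that the blow-ups used in [ABTW] preserve log canonical locally free foliations. They deduced an orbifold resolution for pull-backs of such foliations.

Weights cannot always be avoided in foliation theory: general vector fields in dimension three cannot be resolved by blow-ups with smooth centres [P, §1.4]. We show that they can be avoided in principalization and in these applications.

### 1.3. New results

A *chain* $\Theta$ is a finite sequence of foliations $\theta^{(1)}\subset\dots\subset\theta^{(\ell)}$. A centre is $\Theta$-admissible if it is admissible for every member. The transform of a chain is a chain.

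**Theorem A.** *Let $\Theta$ be a chain of foliations, of any ranks and with any singularities, on a log manifold $(M,E)$. Let $I$ be a coherent ideal with nonzero stalks, and let $M_0\subset M$ be open and relatively compact. There is a finite sequence of blow-ups*
$$(M_r,E_r,\Theta_r,I_r)\to\dots\to(M_0,E_0,\Theta_0,I_0)$$
*such that each centre $C_i\subset M_i$ is smooth, $\Theta_i$-admissible and contained in $V(I_i)$, and $I_r=\mathcal O_{M_r}$. In particular $I\mathcal O_{M_r}$ is locally generated by a monomial in $E_r$. The construction is functorial for submersions, in the sense of §3.*

**Theorem B.** *If a member of $\Theta$ is log smooth, or $R$-monomial, or log canonical and locally free, then so are all its transforms in Theorem A.*

Together these remove the rank hypothesis from [B1, Theorem 1.1]. That paper uses the saturation of $\theta'$ in place of $\theta'$, which makes no difference to the conclusion (Remark 5.3). Local freeness is automatic for saturated foliations of rank one. In rank two it cannot be dropped (Example 5.4).

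The fibres of a submersion form a $\mathbb Z$-monomial foliation. Hence, over relatively compact sets, **every smooth family of ideals has a uniform resolution** in the sense of [B1, §1.2]. In [B1] this is proved for one-dimensional fibres, and derived from [V] for flat one-parameter families.

**Theorem C.** *Let $(X,D)$ and $(B,E_B)$ be log manifolds with $X$ connected, and let $f:X\to B$ be analytic. Let $\mathcal G^{(1)}\subset\dots\subset\mathcal G^{(\ell)}$ be foliations on $(B,E_B)$. Suppose that*
$$df(T_xX)+\mathcal G^{(1)}(f(x))=T_{f(x)}B\quad\text{for some }x\in X.$$
*Let $X_0\subset X$ be connected, open and relatively compact. Then there are a finite sequence of blow-ups $(X',D')\to(X_0,D)$ and foliations $\mathcal F^{(a)}$ on $(X',D')$ such that:*

1. *$\mathcal F^{(a)}$ agrees with the inverse image of $\mathcal G^{(a)}$ on a dense open set;*
2. *if $\mathcal G^{(a)}$ belongs to one of the three classes, then $\mathcal F^{(a)}$ belongs to the same class.*

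**Corollary D.** *With $X$ and $X_0$ as above, let $g_1,\dots,g_N$ be nonzero meromorphic functions on $X$. Let $\omega_i=\sum_j\lambda_{ij}\,dg_j/g_j$, with $\lambda_{ij}$ in a subfield $R\subset\mathbb K$, and suppose $\omega_1\wedge\dots\wedge\omega_q\not\equiv0$. After a finite sequence of blow-ups of $X_0$, all the foliations*
$$\{\xi\in \mathrm{Der}_{X'}(-\log D'):\ \omega_1(\xi)=\dots=\omega_a(\xi)=0\},\qquad 1\le a\le q,$$
*are log smooth and $R$-monomial.*

A monomial foliation of codimension $a$ has $a$ independent monomial first integrals at each point. So Corollary D solves [B3, Problem 1.2] in the stronger form posed there, with smooth centres. Earlier results in arbitrary dimension use local blow-ups [B3], orbifolds [ABTW], or, for rational first integrals, general modifications [AK].

### 1.4. The method

In rank at least two, the order of $I$ along $\theta$ can increase under admissible blow-ups [B2, §1.1]. We measure the order along an auxiliary module $\Phi\subset\theta$ instead. It starts as $\theta$, and in the order-reducing steps the *whole* module is multiplied by $u$. Belotto's rank-one computation then applies to $\Phi$. It leaves us with an ideal $K$ that is invariant under $\Phi$, though not under $\theta$.

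The key point is that $K$ is simpler than $I$. We measure this by the *defect* of an ideal: the number of generators of $\theta$ modulo the fields that preserve the ideal. The defect of $K$ is smaller, so we can use induction.

The module $\Phi$ and the defect are the new ingredients. Step 0 and the stabilization argument in §4 come from [B1]. The gluing technique in §3 follows Włodarczyk [W1] and Kollár [K]. The use of a graph in §6 comes from [ATW, ABTW].

## 2. Local lemmas

We use two standard facts, both checked in coordinates.

**(F1)** Every centre is $\mathcal D$-admissible, and $\mathcal D'=\sigma^*\mathcal D_C$ equals $\mathrm{Der}_{M'}(-\log E')$. Also $u\,\sigma^*\theta\subset\theta'$ for every foliation, because $I_C\theta\subset\theta_C$.

**(F2)** Let $Z$ be a submanifold transverse to all strata of $E$. A submanifold $C\subset Z$ is a centre in $(M,E)$ if and only if it is a centre in $(Z,E|_Z)$. (Both conditions say that the equations of the members of $E$ not containing $C$ have independent differentials on $C$.) In that case the strict transform $Z'$ is the blow-up of $Z$ along $C$, it is transverse to the strata of $E'$, and $E'|_{Z'}=(E|_Z)'$ and $(I_Z)'=I_{Z'}$.

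For a coherent module $\Phi$ of vector fields and an ideal $J$, put
$$\Delta_\Phi J=J+(\xi f:\ \xi\in\Phi,\ f\in J).$$
It suffices to let $\xi$ and $f$ run over generators. We call $J$ *$\Phi$-invariant* if $\Delta_\Phi J=J$. We write $\mu_p(\mathcal N)$ for the minimal number of generators of the stalk $\mathcal N_p$ of a coherent sheaf.

**Lemma 2.1.** *Let $\xi$ be a local section of $\theta$, and $a_t$ an analytic family of functions. The flow of $a_t\xi$ preserves each member of $E$ and each foliation containing $\theta$. It preserves a coherent ideal $J$ if $\xi J\subset J$, or if $a_t=b_th$ with $h\in J$ and $b_t$ analytic.*

*Proof.* In each case, local generators $e_i$ of the sheaf in question satisfy $L_{a_t\xi}e_i=\sum_j c_{ij}(t,\cdot)e_j$ with analytic $c_{ij}$. Their pull-backs by the flow therefore solve a linear differential equation in $t$. So they differ from the $e_i$ by an invertible analytic matrix. ∎

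**Lemma 2.2.** *Let $C$ be $\theta$-admissible and $G\subset\theta_C$ coherent. Let $p\in C$ and $q\in\sigma^{-1}(p)$, and let $k$ be the rank at $p$ of $\theta\to N_C$.*

*(a) Let $\xi_1,\dots,\xi_s\in\theta_p$ generate $(\theta/G)_p$. After a permutation and elementary operations, $\xi_1,\dots,\xi_k$ give a basis of the image of $\theta$ in $N_C$, and the other $\xi_i$ are tangent to $C$. Then, at $q$,*
$$\theta'=\sigma^*G+\langle u\sigma^*\xi_1,\dots,u\sigma^*\xi_k,\ \sigma^*\xi_{k+1},\dots,\sigma^*\xi_s\rangle .$$

*(b) We have $\mu_q(\theta'/\sigma^*G)\le\mu_p(\theta/G)$.*

*(c) If $\Phi\subset\theta$ has a section $\xi$ with $\xi(p)\notin T_pC$, then*
$$\mu_q\big(\theta'/(\sigma^*G+u\,\sigma^*\Phi)\big)\le\mu_p(\theta/G)-1 .$$

*Proof.* The image of $\theta_p$ in $N_{C,p}$ is a free $\mathcal O_{C,p}$-module of rank $k$, generated by the images of the $\xi_i$. By Nakayama's lemma, $k$ of these form a basis. Subtract suitable combinations of them from the other $\xi_i$. Then
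$$\theta_C=G+I_C\langle\xi_1,\dots,\xi_k\rangle+\langle\xi_{k+1},\dots,\xi_s\rangle .$$
This gives (a), and (b) follows.

In (c), the image of $\xi$ under $(\theta/G)\otimes\mathbb K(p)\to T_pM/T_pC$ is nonzero. So $\xi$ belongs to a minimal system of generators of $(\theta/G)_p$, and it can be taken as $\xi_1$ in (a). The generator $u\sigma^*\xi_1$ lies in $u\sigma^*\Phi$. ∎

Call a submanifold $Z$ *transverse to $\theta$* if $\theta\to N_Z$ is surjective. It is then transverse to the strata of $E$. The restrictions of the sections of $\theta$ tangent to $Z$ form a foliation $\theta|_Z$ on $(Z,E|_Z)$.

**Lemma 2.3.** *Let $H$ be a hypersurface transverse to $\theta$, and $C\subset H$ a centre. Then $C$ is $\theta$-admissible if and only if it is $\theta|_H$-admissible. In that case $H'$ is transverse to $\theta'$, and $\theta'|_{H'}=(\theta|_H)'$.*

*Proof.* Locally $H=\{x=0\}$, and $\xi x=1$ for some $\xi\in\theta$. Put $\mathcal A=\{\eta\in\theta:\eta x=0\}$. Then $\theta=\mathcal O\xi\oplus\mathcal A$, and $\theta|_H$ consists of the restrictions of sections of $\mathcal A$. In $N_C=\mathcal O_C\,\xi\oplus N_{C/H}$, the image of $\theta$ is the direct sum of $\mathcal O_C\,\xi$ and the image of $\theta|_H$. This proves the first assertion.

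Next, $\theta_C=I_C\xi\oplus\mathcal A_C$, so $\theta'=\langle u\sigma^*\xi\rangle+\sigma^*\mathcal A_C$. The equation of $H'$ is $x'=x/u$. All these fields preserve the ideal $(u)$. Hence $(u\sigma^*\xi)x'\equiv1$ and $(\sigma^*\mathcal A_C)x'\equiv0$ modulo $x'$. So $H'$ is transverse, and $\theta'|_{H'}$ is generated by the restriction of $\sigma^*\mathcal A_C$. This is $(\theta|_H)'$. ∎

**Lemma 2.4.** *Let $\pi:(\tilde M,\tilde E)\to(M,E)$ be a sequence of blow-ups, and let $m,v$ be local monomials in the equations of $\tilde E$. Suppose that $\tilde\Phi=m\,\pi^*\Phi$ consists of analytic fields tangent to $\tilde E$. Then*
$$\Delta^j_{\tilde\Phi}\big(v^{-1}I\mathcal O_{\tilde M}\big)=v^{-1}\sum_{i=0}^j m^i\,(\Delta^i_\Phi I)\,\mathcal O_{\tilde M}.$$

*Proof.* Every Laurent monomial $w$ in the equations of $\tilde E$ satisfies $\tilde\Phi(w)\subset w\mathcal O$. Also $(m\pi^*\xi)(\pi^*f)=m\,\pi^*(\xi f)$. The Leibniz rule gives
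$$\Delta_{\tilde\Phi}(wJ\mathcal O)=wJ\mathcal O+wm\,(\Delta_\Phi J)\mathcal O$$
for every ideal $J$ on $M$. Now induct on $j$. ∎

## 3. Resolution functors

A *datum* $\mathfrak X=(M,E,\Theta,I;S)$ consists of a log manifold, a chain, a coherent ideal and a compact set $S\subset M$. Everything is regarded as a germ along $S$. After a blow-up, $S$ is replaced by its preimage. A blow-up is *empty* if its centre misses $S$. We now allow $I$ to vanish on components of $M$; blowing up such a component deletes it.

A *resolution* of $\mathfrak X$ is a finite sequence of blow-ups with $\Theta_i$-admissible centres $C_i\subset V(I_i)$, ending with $I_r=\mathcal O$.

A *morphism* $\varphi:\mathfrak Y\to\mathfrak X$ is a submersion taking the compact set of $\mathfrak Y$ into $S$, such that the boundary, ideal and foliations of $\mathfrak Y$ are the inverse images of those of $\mathfrak X$. Locally $\varphi$ is a projection $M\times\mathbb K^s\to M$, and the inverse image of $\theta$ is generated by $\theta$ and the vertical fields. Resolutions pull back to resolutions.

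A class of data is *local* if it is defined by open conditions on the germs at the points of $S$. A *resolution functor* $P$ on such a class assigns to each datum a resolution without empty blow-ups. We require that, for every morphism in the class, $P(\mathfrak Y)$ is $\varphi^*P(\mathfrak X)$ with the empty blow-ups deleted.

The only deep result needed for Theorem A is the following. It is also the input used in [B1].

**Functorial Hironaka theorem** ([BM, Theorem 1.3] and its analytic version; [W2]). *There is a resolution functor on the class of all data with empty chain.*

This is functorial resolution of the marked ideal $(I,1)$. By convention, the components on which $I=0$ are blown up first.

**Lemma 3.1.** *Let $P$ be a resolution functor on a local class containing $\mathfrak X$.*

*(a) If $\varphi_0,\varphi_1:\mathfrak Y\to\mathfrak X$ are morphisms and local isomorphisms, then $\varphi_0^*P(\mathfrak X)=\varphi_1^*P(\mathfrak X)$, including the positions of the empty blow-ups.*

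*(b) Let $\xi$ be a germ of a vector field at $p\in S$ whose flow preserves $E$, $\Theta$ and $I$. Then its successive lifts are analytic and tangent to all centres of $P(\mathfrak X)$.*

*Proof.* (a) No blow-up becomes empty under $\mathrm{id}\sqcup\varphi_i:\mathfrak X\sqcup\mathfrak Y\to\mathfrak X$. So both pull-backs equal $P(\mathfrak X\sqcup\mathfrak Y)$.

(b) Choose small compact neighbourhoods $S_2\subset\operatorname{int}S_1$ of $p$ in $M$. Let $\mathfrak X_1,\mathfrak X_2$ be the data obtained by replacing $S$ with $S_1,S_2$. For small $t$ the flow gives morphisms $\varphi_t:\mathfrak X_2\to\mathfrak X_1$. By (a), $\varphi_t^*P(\mathfrak X_1)$ does not depend on $t$.

So the first centre is invariant under the flow near $p$. Then $\xi$ and its flow lift, the lifted flow preserves the second centre, and so on. Finally, $P(\mathfrak X)$ and $P(\mathfrak X_1)$ agree near $p$ up to empty blow-ups, as one sees by replacing both compact sets with $\{p\}$. ∎

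From now on, $\theta$ denotes the smallest member of a nonempty chain $\Theta$. Lemmas 2.1 and 3.1(b) give the following.

**Corollary 3.2.** *If $G\subset\theta$ is coherent and $I$ is $G$-invariant, then the successive pull-backs of $G$ are tangent to all centres of $P(\mathfrak X)$. In particular they are contained in the transforms of $\theta$.*

Next we treat ideals of order one along $\theta$.

**Proposition 3.3.** *Fix $\ell\ge1$. A resolution functor $\mathcal R$ on all data of dimension $\le n-1$ with chains of length $\ell$ determines a resolution functor $\mathcal Q$ on the data $(M,E,\Theta,T;S)$ of dimension $\le n$ with chains of length $\ell$ and $\Delta_\theta T=\mathcal O$.*

*Proof.* **Local construction.** Since $\Delta_\theta T=\mathcal O$, there is a finite *atlas* $(U_\alpha,H_\alpha,S_\alpha)$ with the following properties:

* $U_\alpha$ is open, and $H_\alpha\subset U_\alpha$ is a closed, possibly empty, hypersurface transverse to $\theta$, with $I_{H_\alpha}\subset T$;
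* $S_\alpha\subset S\cap U_\alpha$ is compact, and the interiors of the $S_\alpha$ in $S$ cover $S$.

Each $H_\alpha$ is transverse to every member of $\Theta$. Form the datum
$$\mathfrak H=\bigsqcup_\alpha\,(H_\alpha,\ E|_{H_\alpha},\ \Theta|_{H_\alpha},\ T\mathcal O_{H_\alpha};\ S_\alpha\cap H_\alpha).$$
Blow up $\bigsqcup U_\alpha$ along the successive centres of $\mathcal R(\mathfrak H)$. They are admissible by Lemma 2.3. By (F2), at each stage the transform of $T$ contains the ideal of the strict transform of $H_\alpha$, and it restricts there to the transform of $T\mathcal O_{H_\alpha}$. So we obtain resolutions over all the $S_\alpha$, with a common indexing.

**Agreement on overlaps.** Let $p\in S_\alpha\cap S_\beta$. We show that the two sequences agree near $p$, index by index. If $p\notin V(T)$, all the blow-ups are empty there.

Otherwise let $x_\alpha,x_\beta\in T_p$ be equations of $H_\alpha,H_\beta$. Choose $\xi\in\theta_p$ transverse to both, and rescale the equations so that $\xi x_\alpha(p)=\xi x_\beta(p)=1$. Put
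$$h=x_\beta-x_\alpha,\qquad x_t=x_\alpha+th,\qquad \eta_t=-\frac{h}{\xi x_t}\,\xi .$$
The field $\eta_t$ vanishes at $p$, so its flow $\psi_t$ is defined near $p$ for $0\le t\le1$. Since $\partial_tx_t+\eta_tx_t=0$, the map $\psi_1$ takes $H_\alpha$ to $H_\beta$. By Lemma 2.1 it preserves $E$, $\Theta$ and $T$.

Thus the inclusion and $\psi_1$ are two morphisms from the germ $(H_\alpha,p)$ to $\mathfrak H$. By Lemma 3.1(a), $\psi_1$ carries the $\alpha$-sequence to the $\beta$-sequence, index by index.

Suppose the first $i$ blow-ups agree, and let $T_i$ be the common transform of $T$. For each blow-up, (F1) gives
$$\sigma^*(T\mathcal D)=T'\cdot u\sigma^*\mathcal D\subset T'\mathcal D'.$$
As $\eta_t\in T\mathcal D$, it lifts to an analytic field on $M_i$ that vanishes on $V(T_i)$. The flow of this lift is defined near the compact fibre over $p$, lifts $\psi_t$, and fixes $V(T_i)$ pointwise. The next two centres lie in $V(T_i)$ and correspond under the lift of $\psi_1$. Hence they are equal.

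The local sequences therefore glue to a resolution along $S$.

**Functoriality.** The result does not depend on the atlas: compare two atlases with their union, using the functoriality of $\mathcal R$. An atlas pulls back to an atlas under a morphism, and this induces a morphism of the data $\mathfrak H$. So $\mathcal Q$ is a resolution functor. ∎

## 4. Proof of Theorem A

We construct a resolution functor $\mathcal R$ on all data with chains of length $\ell$, by induction on $\ell$. Theorem A follows by taking $S=\overline{M_0}$. The case $\ell=0$ is Hironaka's theorem. Let $\ell\ge1$, and let $\mathcal R^-$ be the functor for length $\ell-1$.

**Invariant ideals.** Suppose $J$ is $\theta$-invariant. Apply $\mathcal R^-$ to the datum with ideal $J$ and with $\theta$ omitted from the chain. The flow of any section of $\theta$ preserves this datum. By Lemma 3.1(b), all lifts of $\theta$ are tangent to all centres. So the transforms of $\theta$ are its pull-backs, and the centres are admissible for the whole chain.

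**The defect.** Put $\mu(\mathcal N)=\max_{p\in S}\mu_p(\mathcal N)$. The sheaf
$$\operatorname{Stab}(I)=\{\xi\in\theta:\xi I\subset I\}$$
is coherent, being the kernel of $\theta\to\mathcal Hom(I,\mathcal O/I)$. The *defect* of the datum is the integer $\mu(\theta/\operatorname{Stab}(I))$. The data of dimension $\le n$ and defect $\le e$ form a local class.

**The algorithm $\mathcal R$.** After each blow-up, the letters $M,E,\Theta,\theta,I,S$ denote the transforms.

> **Step 0.** Choose $\nu$ such that $J=\Delta_\theta^\nu I$ is $\theta$-invariant. Resolve $J$ by $\mathcal R^-$, as above. Then set $\Phi=\theta$.
>
> For $j=\nu,\nu-1,\dots,1$, perform the following two steps.
>
> **Step A$_j$.** Resolve $T=\Delta_\Phi^{j-1}I$ by $\mathcal Q$. At each blow-up replace $\Phi$ by $u\,\sigma^*\Phi$.
>
> **Step B$_j$.** With the new $\Phi$ and $I$, put $K=\Delta_\Phi^{j-1}I$. If $K\ne\mathcal O$, resolve $K$ by a recursive call of $\mathcal R$. At each blow-up replace $\Phi$ by $\sigma^*\Phi$.

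The recursive call has its own auxiliary module and does not use $\Phi$. The number $\nu$ exists because the chain $\Delta^i_\theta I$ stabilizes at each stalk, hence near each point, and $S$ is compact.

**Proposition 4.1.** *For all $n$ and $e$, the algorithm is well defined, terminates, and is a resolution functor on the data of dimension $\le n$ and defect $\le e$.*

*Proof.* We induct on $n$, and for fixed $n$ on $e$.

If the defect is $0$, then $J=I$. Step 0 resolves $I$ and all later steps are empty. This settles the cases $e=0$ and $n=0$.

Let $n,e\ge1$. By induction and Proposition 3.3, $\mathcal Q$ is available in dimension $\le n$. Let $G$ be $\operatorname{Stab}(I)$ for the initial datum, and replace it by $\sigma^*G$ at each blow-up. We show that the following hold at the start of Step A$_j$:

* **(I)** $G$ and $\Phi$ are contained in $\theta$, the ideal $I$ is $G$-invariant, and $[G,\Phi]\subset G+\Phi$.
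* **(II)** $\mu(\theta/G)\le e$ and $\mu\big(\theta/(G+\Phi)\big)\le e-1$.
* **(III$_j$)** $\Delta_\Phi^jI=\mathcal O$.

We first make two observations about (I).

*It implies that every $\Delta^i_\Phi I$ is $G$-invariant.* This follows by induction on $i$ from $\gamma\xi f=\xi\gamma f+[\gamma,\xi]f$, for $\gamma\in G$ and $\xi\in\Phi$.

*It persists under a blow-up whose centre lies in $V(I)$ and is $G$-invariant.* Here $\Phi$ may be replaced by $u\sigma^*\Phi$, or by $\sigma^*\Phi$ if the centre is also $\Phi$-invariant. The inclusions in $\theta'$ are clear. The rest follows from the Leibniz rule, since $\sigma^*G$ preserves the ideal $(u)$.

**Step 0.** Since $I\subset J$, and this inclusion passes to transforms, the centres lie in $V(I)$. They are $\theta$-invariant, hence $G$-invariant. So (I) holds with $\Phi=\theta$. The first inequality of (II) follows from Lemma 2.2(b). The second reads $0\le e-1$. By Lemma 2.4 with $m=1$, the new ideal $\Delta^\nu_\Phi I$ is the transform of $J$, which is $\mathcal O$. This is (III$_\nu$).

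**Step A$_j$.** By (III$_j$) we have $\Delta_\Phi T=\mathcal O$, and so $\Delta_\theta T=\mathcal O$. Thus $\mathcal Q$ applies. Its centres lie in $V(I)$ because $I\subset T$. They are $G$-invariant by Corollary 3.2. So (I) and the first inequality of (II) persist.

Let $\pi_i$ be the composite of the first $i$ blow-ups of this step. Let $m_i$ be the product of the pull-backs of their exceptional equations. Then
$$T_i=m_i^{-1}T\mathcal O,\qquad I_i=m_i^{-1}I\mathcal O,\qquad \Phi_i=m_i\,\pi_i^*\Phi .$$
Lemma 2.4 gives
$$\Delta_{\Phi_i}T_i=m_i^{-1}(T\mathcal O+m_i\mathcal O)=\mathcal O .$$
Since $T_i\subset I_{C_i}$, at every point $p\in C_i$ some section of $\Phi_i$ has value outside $T_pC_i$. Lemma 2.2(c), together with the first inequality of (II), now gives the second inequality at all points over $C_i$. Elsewhere nothing changes. So (II) persists.

Let $\tilde I,\tilde\Phi,m$ be the final values of $I_i,\Phi_i,m_i$. As $T$ has been resolved,
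$$(\Delta_\Phi^{j-1}I)\,\mathcal O=T\mathcal O=(m).$$
By Lemma 2.4,
$$K=\Delta^{j-1}_{\tilde\Phi}\tilde I=\sum_{i=0}^{j-1}m^{i-1}(\Delta^i_\Phi I)\,\mathcal O .$$
The last summand is $(m^{j-1})$. By the same lemma and (III$_j$),
$$\Delta_{\tilde\Phi}K=K+m^{j-1}(\Delta^j_\Phi I)\,\mathcal O=K+(m^{j-1})=K .$$
So $K$ is invariant under the new $\Phi$.

**Step B$_j$.** By (I), $K$ is also $G$-invariant. Hence $G+\Phi\subset\operatorname{Stab}(K)$, and (II) shows that **$K$ has defect at most $e-1$**. By induction, the recursive call terminates and is given by a resolution functor.

Its centres lie in $V(I)$ because $I\subset K$. They are $(G+\Phi)$-invariant by Corollary 3.2. So (I) persists. Lemma 2.2(b), applied to $G$ and to $G+\Phi$, shows that (II) persists. By Lemma 2.4 with $m=1$, the new ideal $\Delta_\Phi^{j-1}I$ is the transform of $K$, which is $\mathcal O$. This is (III$_{j-1}$).

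After Step B$_1$ we have (III$_0$), that is, $I=\mathcal O$. Every centre was $\Theta$-admissible. So the algorithm produces a resolution.

**Functoriality.** Increasing $\nu$ only adds steps in which $T=K=\mathcal O$. So the result does not depend on $\nu$.

Let $\mathfrak Y\to\mathfrak X$ be a morphism, and use the same $\nu$ for both data. Suppose that, up to some step and up to empty blow-ups, the sequence for $\mathfrak Y$ is the pull-back of that for $\mathfrak X$. In a local product chart, the auxiliary module of $\mathfrak Y$ then agrees, modulo vertical fields, with the module generated by $\Phi$. So the next ideal $J$, $T$ or $K$ for $\mathfrak Y$ is the inverse image of the one for $\mathfrak X$. The next step therefore commutes with the morphism, by the functoriality of $\mathcal R^-$, of $\mathcal Q$, or of $\mathcal R$ in defect $\le e-1$. ∎

Every datum has finite dimension and defect. This proves Theorem A. ∎

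## 5. The three classes of singularities

Theorem B follows from part (a) of Proposition 5.2 below. Preservation statements of this kind are due to Belotto for monomial foliations [B2, Proposition 4.4], to [ABTW] for log smooth foliations, and to [BS] for complex log canonical locally free foliations. We give short proofs, valid over both fields and for our transform.

### 5.1. Log canonical foliations

Let $n=\dim M$, and let $\mathrm{vol}$ be a local generator of $\Omega^n_M(\log E)$. If $\theta$ has a local basis $\xi_1,\dots,\xi_d$, put $\Omega=\iota_{\xi_1}\cdots\iota_{\xi_d}\mathrm{vol}$. If $\theta$ is saturated but not locally free, let $\Omega$ be a logarithmic $(n-d)$-form defining $\theta$ whose coefficients have no common factor.

The foliation is *log canonical* if
$$\operatorname{ord}_F\pi^*\Omega\le\operatorname{ord}_F\pi^*\mathrm{vol}$$
for every sequence of blow-ups $\pi$ and every exceptional divisor $F$. Centres of codimension one are allowed, and orders are taken as logarithmic forms. The right side minus the left side is the log discrepancy $a(F)+\epsilon(F)$, so this is the usual definition ([B1, §2.1], [BS, §2.6]).

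A *test map* is a generically submersive analytic germ $\varphi:(\mathbb K^N,0)\to M$, with source coordinates $(t,y)$, under which each equation of $E$ pulls back to a unit times a power of $t$. We write $\operatorname{ord}$ for the order of a logarithmic form along $t=0$.

**Lemma 5.1.** *The foliation is log canonical if and only if $\operatorname{ord}\varphi^*\Omega\le\operatorname{ord}\varphi^*\mathrm{vol}$ for every test map. In particular the property is local.*

*Proof.* The germ of $\pi$ at a general point of $F$ is a test map. This gives one implication.

Conversely, suppose $a=\operatorname{ord}\varphi^*\mathrm{vol}<\operatorname{ord}\varphi^*\Omega$. Write
$$t^{-a}\varphi^*\mathrm{vol}=\sum_{|L|=n-1}c_L\,\frac{dt}t\wedge dy_L+\sum_{|L|=n}c'_L\,dy_L .$$
We substitute $t=\tau^{n+1}$ and choose $y$ as follows.

* If some $c_L$ is not identically zero on $t=0$, move the origin along $t=0$ so that $c_L(0)\neq0$. Put $y_L=(\tau s_2,\dots,\tau s_n)$.
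* Otherwise all $c_L$ are divisible by $t$. Move the origin so that some $c'_L(0)\ne0$. Put $y_L=(\tau,\tau s_2,\dots,\tau s_n)$.

Set the other $y$'s equal to zero. The resulting map $\psi(\tau,s)$ has source of dimension $n$ and sends $\{\tau=0\}$ to one point $p$. Along $\tau=0$,
$$\operatorname{ord}\psi^*\mathrm{vol}\le(n+1)a+n<(n+1)(a+1)\le\operatorname{ord}\psi^*\Omega .$$

Take coordinates $x$ at $p$ adapted to $E$. The components of $\psi$ are power series in $\tau$ with coefficients polynomial in $s$. Truncating them at a high power of $\tau$ preserves the strict inequality. So we may assume that $\psi$ is a dominant polynomial map.

Then $\operatorname{ord}_\tau$ restricts on $\mathbb K(x)$ to a multiple of a divisorial valuation centred at $p$. By Zariski's lemma [KM, Lemma 2.45] and Hironaka's theorem, this valuation is given by an exceptional divisor $F$ of a sequence of blow-ups with centres over $p$. Such centres define a sequence of blow-ups of $M$.

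At a general $\mathbb K$-point of $\{\tau=0\}$, the map $\psi$ lifts to this model and induces a local isomorphism from $\{\tau=0\}$ to $F$. Orders of logarithmic forms along $\tau=0$ are therefore the orders along $F$ multiplied by the ramification index. So $F$ violates log canonicity. ∎

### 5.2. Preservation

**Proposition 5.2.** *Each of the three classes is preserved by:*

*(a) admissible blow-ups;*

*(b) restriction to a transverse submanifold;*

*(c) passing from $\mathcal G$ on $(B,E_B)$ to $\mathrm{Der}_X(-\log D)\oplus\mathcal G$ on the product of $(X,D)$ and $(B,E_B)$.*

*Proof.* Let $C$ be admissible, with $\theta\to N_C$ of rank $k$ at $p\in C$. Near $p$ there is a splitting
$$M=\mathbb K^k\times N,\qquad E=\mathbb K^k\times E_N,\qquad\theta=\langle\partial_{x_1},\dots,\partial_{x_k}\rangle\oplus\mathcal O_M\,\theta|_N,\qquad x_i\in I_C. \tag{1}$$
Indeed, if $k>0$, choose $x_1\in I_C$ and $\xi\in\theta$ with $\xi x_1=1$, and straighten $\xi$ to $\partial_{x_1}$. Generators of $\{\eta\in\theta:\eta x_1=0\}$ satisfy a linear differential equation in $x_1$, so they may be replaced by their values at $x_1=0$. The same holds for the equations of $E$. Now use Lemma 2.3 and induct on $k$. If $C$ is transverse, then $C=\{0\}\times N$.

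**Log smooth foliations.** Part (c) is clear, and (b) follows from (1). For (a), normalize a basis of $\theta$ as in Lemma 2.2(a) with $G=0$. Extend it to a basis of $\mathcal D$, and normalize this larger basis without changing the given elements. Lemma 2.2(a) and (F1) then give a basis of $\mathcal D'$ containing a basis of $\theta'$.

**Log canonical locally free foliations.** We use Lemma 5.1.

In (c) we have $\Omega=\pm\Omega_B$ and $\mathrm{vol}=\mathrm{vol}_X\wedge\mathrm{vol}_B$. A test map projects to a test map of $B$, so $\operatorname{ord}\mathrm{vol}\ge\operatorname{ord}\mathrm{vol}_B\ge\operatorname{ord}\Omega_B$.

In (1), $\theta|_N$ is locally free, and we may take $\Omega=\Omega_N$ and $\mathrm{vol}=dx_1\wedge\dots\wedge dx_k\wedge\mathrm{vol}_N$. Test maps of the form $\mathrm{id}\times\varphi$ show that $\theta|_N$ is log canonical. This includes (b).

For (a), Lemma 2.2(a) shows that $\theta'$ is locally free, with a basis obtained by multiplying $k$ of the lifted basis fields by $u$. Write $\sigma^*\mathrm{vol}=u^c\,\mathrm{vol}'$. Omitting pull-back signs and units,
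$$\Omega'=u^{k-c}\,\Omega_N,\qquad \mathrm{vol}'=u^{k-c}\,\frac{dx_1}u\wedge\dots\wedge\frac{dx_k}u\wedge\mathrm{vol}_N .$$
Each $dx_i/u$ is a logarithmic form on $M'$, because $u$ divides $x_i$. A test map of $M'$ projects to a test map of $N$. Hence
$$\operatorname{ord}\mathrm{vol}'-\operatorname{ord}\Omega'\ \ge\ \operatorname{ord}\mathrm{vol}_N-\operatorname{ord}\Omega_N\ \ge\ 0 .$$

**Monomial foliations.** Part (c) is clear. Since denominators can be cleared, we may assume that $R$ is a field.

Take monomial coordinates $(w,z)$ at $p$. The space $\theta(p)$ is spanned by the $\partial_{w_i}$, so we can replace $k$ of the $w_i$ by functions $x_1,\dots,x_k\in I_C$. The form of $\theta$ is unchanged, because $\theta$ is the inverse image of $\langle\delta_i\rangle$ under the projection $z$. If $C$ is transverse, then $C=\{x=0\}$, and (b) follows.

In general the $\partial_{x_i}$ give a basis of the image of $\theta$ in $N_C$. The remaining $\partial_{w_i}$ and the $\delta_i$ kill all the $x_j$, so they are tangent to $C$. Hence there is a partition $z=(z_A,z_B)$ with
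$$C=\{x=0,\ z_a=g_a(z_B)\text{ for }a\in A\}.$$
Since $C$ is a centre, we can arrange that $z_B$ includes the equations of all members of $E$ not containing $C$. For the other members $g_a=0$. Tangency gives $\delta_ig_a=\alpha_{ia}g_a$. So replacing $z_a$ by $z_a-g_a$ preserves the form of $\theta$ and $E$, and makes $C=\{x=z_A=0\}$.

In each standard chart of the blow-up, the basis $u\partial_{x_i},\partial_{w_i},\delta_i$ of $\theta'$ consists of coordinate fields and of diagonal fields with coefficients in $R$.

Such a system has the required form at every point $q$ of the chart. To see this, rename the chart coordinates $(w,z)$ and the diagonal fields $\delta_i$. Row-reduce $(\alpha_{ij})$ on the columns with $z_j(q)\neq0$, with pivots $j_1,\dots,j_s$. Take as new coordinates $t_i=\log(z_{j_i}/z_{j_i}(q))$ and, for the other $j$, the functions
$$z_j\exp\Big(-\sum_{i\le s}\alpha_{ij}t_i\Big)-z_j(q).$$
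Then $\delta_i=\partial_{t_i}$ for $i\le s$, and the other $\delta_i$ remain diagonal.

It remains to check saturation. A free submodule of $\mathcal D'$ is saturated exactly when its maximal minors have no common factor. In a standard chart these minors are constant multiples of monomials, so an irreducible common factor would be a coordinate. It is not $u$, since the basis fields are independent in $\mathcal D'$ at points where only $u$ vanishes. It is not another coordinate, since $\theta$ is saturated and $\sigma$ is an isomorphism off $F$. ∎

This proves Theorem B.

**Remark 5.3.** Log smooth and monomial foliations are saturated. So are complex log canonical locally free foliations, since a common factor of the coefficients of $\Omega$ would give a divisor violating the definition. In the real case, saturation divides $\Omega$ by an analytic function, which preserves log canonicity. So the saturated transforms used in [B1] are also monomial, respectively log canonical.

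**Example 5.4 (local freeness is necessary).** On $\mathbb C^3$, with $E=\emptyset$, let
$$f=x^2+y^3+z^3,\qquad\theta=\{\xi:\xi f=0\},\qquad I=(x,y,z).$$
Then $\theta$ is saturated of rank two, and $\Omega=df$.

This foliation is log canonical. If $f$ is nonconstant on a divisor $F$, then $\operatorname{ord}_Fdf=0$. If $f=c$ on $F$, then $\operatorname{ord}_Fdf=\operatorname{ord}_F(f-c)\le\operatorname{ord}_F\mathrm{vol}$. The last inequality holds because $\{f=c\}$ is smooth or has a Du Val singularity, so the pair $(\mathbb C^3,\{f=c\})$ is log canonical.

The only resolution of $I$ with centres in $V(I_i)$ is the blow-up of the origin. In the $z$-chart, $f=z^2\big(x^2+z(1+y^3)\big)$. The saturated transform of $\theta$ has
$$\Omega'=\big(2x^2+3z(1+y^3)\big)\frac{dz}z+2x\,dx+3y^2z\,dy,\qquad\mathrm{vol}'=dx\wedge dy\wedge\frac{dz}z .$$
Under the test map $(x,y,z)=(ts_1,s_2,t^2)$, these forms have orders $2$ and $1$. So the transform is not log canonical.

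## 6. Pull-backs and first integrals

*Proof of Theorem C.* Let $M=X\times B$, with the product boundary $E$ and the chain
$$\theta^{(a)}=\mathrm{Der}_X(-\log D)\oplus\mathcal G^{(a)}.$$
Let $\Gamma$ be the graph of $f$. By hypothesis and analyticity, $\Gamma$ is transverse to $\theta^{(1)}$ on a dense open subset. Apply Theorem A to $I_\Gamma$ on $M_0=X_0\times B_0$, where $B_0$ is a relatively compact open neighbourhood of $f(\overline{X_0})$.

Let $\Gamma_i$ be the strict transforms of $\Gamma\cap M_0\cong X_0$. As long as the centres are proper subsets of the $\Gamma_i$, each $\Gamma_i$ is smooth and connected, and $I_i=I_{\Gamma_i}$. Since $I_r=\mathcal O$, there is a first $s$ with $C_s=\Gamma_s$.

Apply (F2) to the part of the boundary formed by $D\times B$ and the exceptional divisors. It shows that $X':=\Gamma_s\to X_0$ is a sequence of blow-ups of the log manifold $(X_0,D)$.

The centre $\Gamma_s$ is admissible, connected and generically transverse to $\theta^{(1)}_s$. So it is transverse everywhere, to every $\theta_s^{(a)}$. In particular $D'=E_s|_{\Gamma_s}$ has simple normal crossings. Adding its remaining members to the boundary of $X'$ amounts to blowing up hypersurfaces, which does not change $X'$.

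Put $\mathcal F^{(a)}=\theta^{(a)}_s|_{\Gamma_s}$. On a dense open set this is the inverse image of $\mathcal G^{(a)}$. It lies in the same classes as $\mathcal G^{(a)}$, by parts (c), (a) and (b) of Proposition 5.2. ∎

*Proof of Corollary D.* Apply Hironaka's theorem near $\overline{X_0}$ to remove the indeterminacies of the $g_j$. They then define an analytic map to $B=(\mathbb P^1)^N$. Give $B$ its toric boundary and coordinates $y_j$.

For each $a\le q$, take the common kernel of the forms $\sum_j\lambda_{ij}\,dy_j/y_j$ with $i\le a$. These kernels form a chain of log smooth $R$-monomial foliations. The condition $\omega_1\wedge\dots\wedge\omega_q\not\equiv0$ says that the map is generically transverse to the smallest of them.

Theorem C now gives log smooth $R$-monomial foliations on $X'$. They are saturated and agree generically with the foliations in the statement, so they are equal to them. ∎
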